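\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{hidelinks=true}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Compact retractions and approximation properties]{Compact retractions and approximation properties in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lipschitz retractions of a separable Banach space onto generating convex and compact subsets. H\'ajek and Medina showed that a finite dimensional decomposition yields such a retraction onto a small set, and that a retraction onto a small set yields the $\pi$-property. We prove that the existence of a small retract is equivalent to the $\pi$-property.

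For retracts of arbitrary size we obtain two results. First, $c_0$ and every $\ell_p$ with $p\ne2$ contain a subspace which has no generating convex compact Lipschitz retract, and which is not even Lipschitz approximable. This answers in the negative a question of Godefroy and Ozawa and a question going back to Kalton.

Second, for $2<p<\infty$ there is a subspace of $\ell_p$ which has a generating convex compact Lipschitz retract but fails the compact approximation property. Thus the smallness assumption in the theorem of H\'ajek and Medina cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

A Lipschitz retraction onto a compact convex set can be regarded as a nonlinear substitute for a sequence of finite rank projections. It is natural to ask how much of the linear approximation theory of a Banach space is reflected in such maps. General references for the two sides of this question are \cite{BL00} and \cite{Cas01}.

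Godefroy and Ozawa \cite{GO14} asked whether every separable Banach space $X$ has a generating convex compact Lipschitz retract (a GCCR), where generating means that its closed linear span is $X$. A space with a GCCR is Lipschitz approximable, that is, its identity is the pointwise limit of uniformly Lipschitz maps with relatively compact ranges. Whether all separable spaces have this weaker property is a question going back to Kalton, see \cite{Kal04}, \cite{Kal12} and \cite{God20}.

H\'ajek and Medina \cite{HM21} constructed a small GCCR in every space with a finite dimensional decomposition (FDD). Their main theorem states that a space with a small Lipschitz retract has the $\pi$-property, and they left open what happens for general convex compact sets. In \cite{HM22} they deduced the bounded approximation property from a weaker quantitative assumption, called flatness. Without any assumption on the size of the retract, Medina \cite{Med23} found $\lambda>1$ and a separable space with no $\lambda$-Lipschitz retraction onto a generating convex compact set. He also proved in \cite{Med22} that $\alpha$-H\"older retractions onto such sets exist in every separable space, for every $\alpha<1$.

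Our first result (Theorem \ref{theopi}) is the converse of the main theorem of \cite{HM21}: the $\pi$-property yields a small GCCR. So the two conditions are equivalent for every infinite dimensional separable space, which was previously known for dual spaces. For a monotone FDD the Lipschitz constant we get is $3+\ep$, in place of the constant $5+\ep$ of \cite{HM21}.

Our second and main result (Theorem \ref{theomain}) is that both of the above questions have a negative answer. Every Banach space containing the spaces $\ell_p^N$ uniformly, for some $p\in[1,\infty]$ other than $2$, has a separable subspace which is not Lipschitz approximable, and so has no GCCR. In particular there are uniformly convex counterexamples, and the exponent $\alpha=1$ cannot be reached in \cite{Med22}.

The spaces we use are those of Szankowski \cite{Sza78}, with a slightly different choice of the partitions, and we use his estimate for the sequence of traces $(\beta_n)$ that goes back to Enflo \cite{Enf73}. Averaging derivatives is also a familiar device, see \cite{GK03}. The difficulty is that a derivative of a Lipschitz map with compact range need not be a compact operator, and the known arguments overcome this by assuming that the range is very close to a finite dimensional subspace. We do not try to produce a compact operator. Instead, we average the derivative over the sum of two Gaussian vectors, one at a fixed level $m$ and a small one at a remote level $n$. Integration by parts expresses both $\beta_m$ and $\beta_n$ through the values of the map, and for these compactness suffices, with no rate.

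The two results might suggest that a GCCR always forces some linear approximation property. Our third result (Theorem \ref{theonocap}) shows that it does not: for $2<p<\infty$, some subspace of $\ell_p$ has a GCCR and fails the compact approximation property. Hence neither smallness in \cite{HM21} nor flatness in \cite{HM22} can be omitted. Godefroy \cite{God20} had observed that the space of Willis \cite{Wil92} is Lipschitz approximable without having the approximation property, but there the approximating maps come from compact linear operators. From Willis we borrow the idea of spreading an increasing scale of spaces along an interval and approximating the identity by shifts. The example may also be compared with a recent result of Jung \cite{Jun26}, who characterizes the compact approximation property by Lipschitz maps whose sets of slopes, rather than ranges, are relatively compact.

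Two questions are not settled here. We do not know whether the bounded approximation property, or even Lipschitz approximability, implies the existence of a GCCR in general; Section \ref{secsub} gives a partial result for subspaces of $\ell_p$. Nor do we decide whether every separable space is approximable by equi-uniformly continuous maps, which holds for spaces with separable dual by \cite{Kal12}.

\section{Preliminaries}

All Banach spaces are real, subspaces are closed, and $B_X$ is the closed unit ball of $X$. We write $A\lesssim B$ if $A\le cB$ for a constant $c$ depending only on the data fixed in the construction at hand, and never on the running indices or points.

\begin{definition}
A Banach space $X$ has the $\pi_\lambda$-property if some net of finite rank projections of norm at most $\lambda$ converges pointwise to the identity. It has the $\pi$-property if this holds for some $\lambda$. It has the compact approximation property (CAP) if the identity is a limit of compact operators, uniformly on compact sets.
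\end{definition}

Suppose that $X$ has the $\pi_\lambda$-property and that $Q$ is a projection onto a finite dimensional subspace $E$. If $S$ is far enough in the net, then $A=Id+(S-Id)Q$ is close to the identity, and $A^{-1}SA$ is a projection whose range contains $E$. So if $X$ is separable and $\lambda'>\lambda$, there is a sequence of finite rank projections of norm at most $\lambda'$ whose ranges increase and have dense union.

\begin{definition}
A GCCR of $X$ is a convex compact set $K\subset X$ with $\overline{\operatorname{span}}\,K=X$ for which there is a Lipschitz map $R:X\to K$ fixing every point of $K$. A separable space $X$ is Lipschitz approximable if there are maps $f_n:X\to X$ with relatively compact ranges and uniformly bounded Lipschitz constants such that $f_n(x)\to x$ for every $x\in X$.
\end{definition}

Both properties are invariant under isomorphisms. The next fact is known, and we recall the argument.

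\begin{lemma}\label{lemmaapprox}
A Banach space with a GCCR is Lipschitz approximable.
\end{lemma}
\begin{proof}
Let $R:X\to K$ be the retraction, let $(x_i)_{i\ge1}$ be dense in $K$, and put $x_0=\sum_i2^{-i}x_i\in K$. For each $i$ we have $x_0\pm t(x_i-x_0)\in K$ when $t>0$ is small. So the increasing union of the sets $n(K-x_0)$ is dense in $H=\overline{\operatorname{span}}(K-x_0)$, and the uniformly Lipschitz maps $R_n(x)=n(R(x_0+x/n)-x_0)$ converge to the identity on $H$. If $H=X$ we are done. Otherwise $H$ is the kernel of some $\varphi\in X^*$ with $\varphi(x_0)=1$, and we take
$$f_n(x)=R_n(x-\varphi(x)x_0)+\max\{-n,\min\{n,\varphi(x)\}\}\,x_0.\qedhere$$
\end{proof}

\begin{definition}[\cite{HM21}]\label{defsmall}
Let $K\subset X$ be bounded and let $(e_n)$ be a sequence with dense linear span in $X$. Denote by $r_n$ the supremum of the radii of the balls of $[e_i]_{i=1}^n$ contained in $K$, and put $h_n=\sup_{x\in K}d(x,[e_i]_{i=1}^n)$. The set $K$ is small if, for some such sequence and some $\ep\in(0,1)$,
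$$0<\frac{h_n}{r_n}\le\frac{1}{2n^2\big((1+2/\ep)^n+2\big)}\quad\text{for infinitely many }n.$$
\end{definition}

\begin{theorem}[\cite{HM21}, Section 4]\label{theoHM}
A separable Banach space which has a Lipschitz retraction onto a small compact subset has the $\pi$-property.
\end{theorem}

Finally, on the algebraic tensor product $X^*\otimes X$ we use the projective norm
$$\|\beta\|_\pi=\inf\Big\{\sum_j\|\varphi_j\|\,\|y_j\|\;:\;\beta=\sum_j\varphi_j\otimes y_j\Big\}.$$
For a linear map $T$ defined on a subspace containing the $y_j$ we write $\beta(T)=\sum_j\varphi_j(Ty_j)$. This number does not depend on the representation.

\section{Small Lipschitz retracts and the $\pi$-property}

As in \cite{HM21}, our retract is the unit ball of a weighted $\ell_1$-type sum, and the retraction interpolates between two consecutive projections. Here the projections need not commute, so applying one of them may increase the earlier terms of the sum. We compensate for this by stopping a little early, with a margin comparable to the distance from the retract.

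Throughout this section $(P_k)_{k\ge0}$ are finite rank projections on $X$ with $P_0=0$ and $\|P_k\|\le\lambda$, whose ranges $E_k$ increase strictly and have dense union. Put $d_k(x)=d(x,E_k)$. Since $Id-P_k$ and $P_{k+1}-P_k$ vanish on $E_k$,
\begin{equation}\label{eqproj}
\|x-P_kx\|\le(1+\lambda)d_k(x),\qquad\|P_{k+1}x-P_kx\|\le2\lambda d_k(x).
\end{equation}
Fix $C>\lambda$, put $B=(1+\lambda)C$ and $M=\frac{C+1}{C-1}$, and choose $\theta\in(0,1/2)$ with
\begin{equation}\label{eqtheta}
\theta B(M+2)\le C-\lambda.
\end{equation}
Let $(w_k)_{k\ge0}$ be any positive numbers such that $W_k:=\sum_{j<k}w_j\le\theta w_k$, and let
$$K=\Big\{x\in X\;:\;\sum_{k\ge0}w_kd_k(x)\le1\Big\}.$$
This set is closed, convex and bounded, it lies within $1/w_k$ of $E_k$, and it contains $W_k^{-1}B_{E_k}$ for $k\ge1$. So it is compact and generating.

Write $\delta(x)=d(x,K)$ and consider the $C$-Lipschitz functions
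$$a_j(x)=\min_{y\in K}\big(d_j(y)+C\|x-y\|\big),\qquad S_k(x)=\sum_{j<k}w_ja_j(x).$$
If $y_j\in K$ attains this minimum, then
$$d_j(x)+(C-1)\|x-y_j\|\le a_j(x)\le d_j(x)+(C+1)\delta(x).$$
Therefore
\begin{equation}\label{eqmin}
a_j(x)\ge d_j(x)+(C-1)\delta(x),\qquad\delta(x)\le\|x-y_j\|\le M\delta(x).
\end{equation}
In particular, for $x\notin K$ the sequence $(S_k(x))$ increases strictly from $0$ to $\infty$. Hence the sets $A_k=\{x\notin K:S_k(x)\le1\le S_{k+1}(x)\}$ cover $X\setminus K$. For $x\in A_k$ we define $t=t(x)\in[0,1]$ and $R(x)$ by
$$S_k(x)+tw_ka_k(x)=1,\qquad R(x)=(1-t)P_kx+tP_{k+1}x.$$
On $A_k\cap A_{k+1}$ both definitions give $P_{k+1}x$. For $x\in K$ we put $R(x)=x$.

\begin{lemma}\label{lemmanear}
If $x\in A_k$, $t=t(x)$ and $y\in K$, then
$$\|P_{k+1}x-y\|\le(\lambda+B\theta)\|x-y\|,\qquad\|R(x)-y\|\le(\lambda+2B\theta+Bt)\|x-y\|.$$
\end{lemma}
\begin{proof}
Let $\rho=\|x-y\|$. Since $a_j(x)\le d_j(y)+C\rho$,
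$$\sum_{j\ge0}w_jd_j(y)\le1\le\sum_{j<k}w_jd_j(y)+tw_kd_k(y)+C\rho(W_k+tw_k).$$
Thus $(1-t)w_kd_k(y)+w_{k+1}d_{k+1}(y)\le C\rho(W_k+tw_k)$, which gives
$$(1-t)d_k(y)\le C(\theta+t)\rho,\qquad d_{k+1}(y)\le C\theta\rho.$$
By \eqref{eqproj} we have $\|P_ix-y\|\le\lambda\rho+(1+\lambda)d_i(y)$ for every $i$, and both estimates follow.
\end{proof}

\begin{prop}\label{propretr}
The map $R$ is a retraction of $X$ onto $K$ with Lipschitz constant at most $L=\lambda+2\lambda C(1+2\theta)$.
\end{prop}
\begin{proof}
Let $x\in A_k$ and $t=t(x)$. We apply Lemma \ref{lemmanear} to the points $y_j$, and use \eqref{eqtheta} and \eqref{eqmin}. For $j<k$,
$$d_j(R(x))\le d_j(y_j)+(C+Bt)\|x-y_j\|\le a_j(x)+tBM\delta(x).$$
For $j=k$,
$$d_k(R(x))=t\,d_k(P_{k+1}x)\le t\big(d_k(y_k)+(\lambda+B\theta)\|x-y_k\|\big)\le t\big(a_k(x)-\theta BM\delta(x)\big).$$
For $j>k$ we have $d_j(R(x))=0$. Adding up,
$$\sum_jw_jd_j(R(x))\le1+tBM\delta(x)(W_k-\theta w_k)\le1,$$
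so $R(x)\in K$.

Now let $x,x'\in A_k$, with parameters $t,t'$. Subtracting the equations that define them, we get
$$(t-t')w_ka_k(x)=t'w_k\big(a_k(x')-a_k(x)\big)+S_k(x')-S_k(x),$$
so $|t-t'|a_k(x)\le C(1+\theta)\|x-x'\|$. Since $d_k\le a_k$, \eqref{eqproj} yields
$$\|R(x)-R(x')\|\le\lambda\|x-x'\|+|t-t'|\,\|P_{k+1}x-P_kx\|\le L\|x-x'\|.$$

Finally, let $x,x'\in X$ be arbitrary. If the segment $[x,x']$ misses $K$, then by \eqref{eqmin} it is covered by finitely many of the closed sets $A_k\cap[x,x']$. As $R$ is $L$-Lipschitz on each of them, it is $L$-Lipschitz on the segment. If the segment contains a point $y\in K$, then Lemma \ref{lemmanear} and $B\le2\lambda C$ give
$$\|R(x)-R(x')\|\le L\|x-y\|+L\|x'-y\|=L\|x-x'\|.\qedhere$$
\end{proof}

\begin{theorem}\label{theopi}
Let $X$ be an infinite dimensional separable Banach space with the $\pi_\lambda$-property, and let $\ep>0$. Then there is a $(\lambda+2\lambda^2+\ep)$-Lipschitz retraction of $X$ onto a small generating convex compact set.
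\end{theorem}
\begin{proof}
Apply Proposition \ref{propretr} with a number slightly larger than $\lambda$ in place of $\lambda$, with $C$ close to that number, and with $\theta$ small. Take a sequence $(e_n)$ whose first $\dim E_k$ terms span $E_k$, for every $k$. For $n=\dim E_k$, $k\ge1$, we have $0<h_n/r_n\le W_k/w_k$. So $K$ is small provided that each $w_k$ is chosen large enough.
\end{proof}

Together with Theorem \ref{theoHM} this gives the announced characterization.

\begin{corollary}
An infinite dimensional separable Banach space has the $\pi$-property if and only if it has a small GCCR, and if and only if some small compact subset of it is a Lipschitz retract.
\end{corollary}

\section{Spaces without generating convex compact retracts}\label{secno}

We begin with a nonlinear version of the trace criterion of Enflo. Compared with the linear criterion, the requirement that the biorthogonal systems be bounded is replaced by a bound on their Gaussian sums. The letters $g_i$ denote independent standard Gaussian variables.

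\begin{prop}\label{propcrit}
Let $X$ be a separable Banach space. For each $n\in\N$ let $(z_i,z_i^*)_{i\in I_n}$ be a nonempty finite biorthogonal system in $X\times X^*$, and put $\beta_n=|I_n|^{-1}\sum_{i\in I_n}z_i^*\otimes z_i$. Suppose that
\begin{enumerate}[\rm(a)]
\item $\sum_n\|\beta_{n+1}-\beta_n\|_\pi<\infty$;
\item there is $M$ such that, for every $n$,
$$\Big(\E\Big\|\sum_{i\in I_n}g_iz_i\Big\|^2\Big)^{1/2}\Big(\E\Big\|\sum_{i\in I_n}g_iz_i^*\Big\|^2\Big)^{1/2}\le M|I_n|;$$
\item for every $x$ in a dense subset of $X$, and all $n$ large enough depending on $x$, we have $z_i^*(x)=0$ for all $i\in I_n$.
\end{enumerate}
Then $X$ is not Lipschitz approximable.
\end{prop}
\begin{proof}
We take the index sets $I_n$ to be disjoint. Let $\sigma_n$ be the first factor in (b), and put
$$\xi_n=\frac1{\sigma_n}\sum_{i\in I_n}g_iz_i,\qquad\xi_n^*=\frac{\sigma_n}{|I_n|}\sum_{i\in I_n}g_iz_i^*.$$
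Then $\E\|\xi_n\|^2=1$, $\E\|\xi_n^*\|^2\le M^2$ and $\E\,\xi_n^*(\xi_n)=1$. Put $\tau_m=\sum_{n\ge m}\|\beta_{n+1}-\beta_n\|_\pi$. We claim that every $L$-Lipschitz map $f:X\to X$ with relatively compact range satisfies
\begin{equation}\label{eqkey}
\big|\E\,\xi_m^*(f(\xi_m))\big|\le L\tau_m\qquad\forall m\in\N.
\end{equation}

Fix $n>m$ and $\delta>0$, and let $w=\xi_m+\delta\xi_n$. Take a finite representation $\beta_m-\beta_n=\sum_j\varphi_j\otimes y_j$, and let $G$ be the finite dimensional space spanned by the $y_j$ and the $z_i$, $i\in I_m\cup I_n$. Let $h:G\to X$ be $L$-Lipschitz and of class $C^1$. The Gaussian integration by parts formula $\E\,g_iF=\E\,\partial F/\partial g_i$, applied to $F=z_i^*(h(w))$, gives
$$\E\,\xi_m^*(h(w))=\E\,\beta_m(dh(w)),\qquad\E\,\xi_n^*(h(w))=\delta\,\E\,\beta_n(dh(w)).$$
Since $\|dh(w)\|\le L$, it follows that
$$\big|\E\,\xi_m^*(h(w))-\delta^{-1}\E\,\xi_n^*(h(w))\big|\le L\sum_j\|\varphi_j\|\,\|y_j\|.$$
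By convolution, the restriction of $f$ to $G$ is a uniform limit of such maps $h$, so the same inequality holds for $f$. Taking the infimum over the representations, we get
\begin{equation}\label{eqtwo}
\big|\E\,\xi_m^*(f(w))\big|\le L\tau_m+\delta^{-1}\big|\E\,\xi_n^*(f(w))\big|.
\end{equation}

Given $\eta>0$, cover $f(X)$ by finitely many balls of radius $\eta$ with centres in the dense set from (c). For large $n$ the functional $\xi_n^*$ vanishes at all the centres, and so $|\E\,\xi_n^*(f(w))|\le M\eta$. Thus, for fixed $\delta$, the last term of \eqref{eqtwo} tends to $0$ as $n\to\infty$. Moreover,
$$\big|\E\,\xi_m^*\big(f(w)-f(\xi_m)\big)\big|\le L\delta\,\E\big(\|\xi_m^*\|\,\|\xi_n\|\big)\le LM\delta.$$
Letting first $n\to\infty$ and then $\delta\to0$, we obtain \eqref{eqkey}.

If a sequence of such maps, with a common constant $L$, converged pointwise to the identity, then dominated convergence and \eqref{eqkey} would give $1\le L\tau_m$ for every $m$. This contradicts (a).
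\end{proof}

We now describe the systems to which the criterion will be applied. The vectors and the computation of the traces are due to Szankowski \cite{Sza78}, see also \cite[Section 1.g]{LT79}. We give the details, since we need to know the sizes of the blocks and will use the construction again in Section \ref{secnocap}.

Fix $p\in[1,\infty]$ with $p\ne2$, let $p'$ be the conjugate exponent, and put $\alpha=\frac1{12}\big|\frac12-\frac1p\big|$. Let $\Omega_n=\{-1,1\}^n$ be the set of words of length $n$, and write $v\sigma$ for the concatenation of two words. For $n\ge2$, the \emph{type} of $\omega\in\Omega_n$ is the triple $(n\bmod3,\omega_{n-1},\omega_n)$. There are twelve types, and we label them by the residues modulo $12$. A position $i\le n-2$ is \emph{free} for a word of type $\tau$ if
$$i\equiv\tau\pmod{12}\ \text{ in the case }p>2,\qquad i\not\equiv\tau\pmod{12}\ \text{ in the case }p<2.$$
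We divide $\Omega_n$ into \emph{cells}: two words lie in the same cell if they have the same type and differ only in free positions. Put $b_n=2^{n/12}$ if $p>2$ and $b_n=2^{11n/12}$ if $p<2$. Up to absolute multiplicative constants, every cell of $\Omega_n$ has $b_n$ elements and there are $2^n/b_n$ cells.

Let $F_n$ be the space $\R^{\Omega_n}$ with the norm
$$|x|_n=\big\|\big(\|x|_B\|_{\ell_2}\big)_{B\text{ a cell of }\Omega_n}\big\|_{\ell_p}.$$
Its dual norm $|\cdot|_n^*$ is given by the same formula with $p'$ in place of $p$. Put
$$\kappa_n=(2^n/b_n)^{1/p}\,b_n^{1/2}.$$

\begin{lemma}\label{lemmagauss}
Let $x$ be a random vector in $\R^{\Omega_n}$ whose coordinates in any single cell are independent standard Gaussian variables. Then
$$\big(\E|x|_n^2\big)^{1/2}\lesssim\kappa_n,\qquad\big(\E(|x|_n^*)^2\big)^{1/2}\lesssim2^n/\kappa_n.$$
\end{lemma}
\begin{proof}
For each cell $B$ we have $\E\exp(\|x|_B\|_{\ell_2}^2/4)=2^{|B|/2}$. By Jensen's inequality,
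$$\E\max_B\|x|_B\|_{\ell_2}^2\le4\log\sum_B2^{|B|/2}\lesssim n+b_n\lesssim b_n.$$
It remains to count the cells and to note that $2^n/\kappa_n=(2^n/b_n)^{1/p'}b_n^{1/2}$.
\end{proof}

Let $\Omega=\bigcup_{n\ge2}\Omega_n$, and let $e_\omega$ and $e_\omega^*$ be the unit vectors and the coordinate functionals of $\R^\Omega$. For $x\in\R^\Omega$ we write $|x|_n$ for the norm of the restriction of $x$ to $\Omega_n$. For a word $v$ of length at least $1$ put
$$z_v=\sum_{a=\pm1}a\,e_{va}+\sum_{a,b=\pm1}e_{vab},\qquad z_v^*=\frac12\sum_{a=\pm1}a\,e_{va}^*.$$
Let $V\subset\R^\Omega$ be the space of all sums $\sum_vt_vz_v$ with arbitrary real coefficients; each coordinate of such a sum has at most two terms. Both $z_v^*$ and $\frac14\sum_{a,b}e_{vab}^*$ take the value $1$ at $z_v$ and vanish at $z_w$ for $w\ne v$. So these two functionals agree on $V$, and $V=\{x:x=\sum_vz_v^*(x)z_v\}$ is closed under coordinatewise convergence. We regard all functionals as restricted to $V$, and put
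$$\beta_n=2^{-n}\sum_{v\in\Omega_n}z_v^*\otimes z_v.$$

\begin{lemma}\label{lemmatrace}
For every $n\ge1$ there is a finite representation $\beta_{n+1}-\beta_n=\sum_j\varphi_j\otimes y_j$, with $\varphi_j\in\operatorname{span}\{e_\omega^*:\omega\in\Omega_{n+2}\}$ and $y_j\in\operatorname{span}\{z_v:v\in\Omega_n\cup\Omega_{n+1}\}$, such that
$$\sum_j|\varphi_j|_{n+2}^*\big(|y_j|_{n+1}+|y_j|_{n+2}+|y_j|_{n+3}\big)\lesssim2^{-\alpha n}.$$
\end{lemma}
\begin{proof}
Using the first formula for the functionals in $\beta_{n+1}$ and the second one in $\beta_n$, we get
$$\beta_{n+1}-\beta_n=2^{-n-2}\sum_{a,b=\pm1}\sum_{v\in\Omega_n}e_{vab}^*\otimes y_{vab},\qquad y_{vab}=b\,z_{va}-z_v.$$
Fix $a$ and $b$. The coefficient of $e_{vab}$ in $y_{vab}$ cancels. Hence $y_{vab}=\sum_\sigma c_\sigma e_{v\sigma}$, where $\sigma$ runs over nine words of length $1$, $2$ or $3$, all different from $ab$, and $|c_\sigma|\le2$. Neither these words nor their coefficients depend on $v$.

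Let $\tau$ be the common type of the words $vab$, and let $D=\{i\le n-1:i\equiv\tau\pmod{12}\}$. Partition $\Omega_n$ into the classes $A$ of words that agree outside $D$. Each class has $2^{|D|}\ge2^{n/12-1}$ elements. For fixed $A$ and $\sigma$, the words $v\sigma$, $v\in A$, have a common type, which is different from $\tau$. So there are two cases.
\begin{itemize}
\item If $p>2$, the words $vab$, $v\in A$, lie in one cell, and the words $v\sigma$, $v\in A$, lie in distinct cells.
\item If $p<2$, the words $vab$, $v\in A$, lie in distinct cells, and the words $v\sigma$, $v\in A$, lie in one cell.
\end{itemize}
Averaging over all signs $(\ep_v)_{v\in A}$, we can write
$$\sum_{v\in A}e_{vab}^*\otimes y_{vab}=\E\Big(\sum_{v\in A}\ep_ve_{vab}^*\Big)\otimes\Big(\sum_{v\in A}\ep_vy_{vab}\Big).$$
For the norms in the statement, the two factors are at most $|A|^{1/2}$ and $18|A|^{1/p}$ in the first case, and at most $|A|^{1/p'}$ and $18|A|^{1/2}$ in the second. In both cases the product is at most $18|A|^{1-12\alpha}$. Summing over the $2^n/|A|$ classes and over $a,b$, and multiplying by $2^{-n-2}$, we get the bound $18|A|^{-12\alpha}\lesssim2^{-\alpha n}$.
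\end{proof}

\begin{theorem}\label{theomain}
Let $p\in[1,\infty]$, $p\ne2$, and let $Y$ be a Banach space containing uniformly isomorphic copies of the spaces $\ell_p^N$, $N\in\N$. Then $Y$ has a separable subspace $X$ which is not Lipschitz approximable. In particular, $X$ has no generating convex compact Lipschitz retract.
\end{theorem}
\begin{proof}
Every subspace of $Y$ of finite codimension $k$ contains the spaces $\ell_p^N$ with the same constant, because it meets the span of each block of $k+1$ basis vectors in a copy of $\ell_p^{N(k+1)}$. By Dvoretzky's theorem, each $F_n$ is $2$-isomorphic to a subspace of some $\ell_p^N$. Hence Mazur's construction of basic sequences gives a subspace $Z\subset Y$ with an FDD whose blocks are uniformly isomorphic to the spaces $F_n$, $n\ge2$. We identify the blocks with these spaces. Then
\begin{equation}\label{eqFDD}
|x|_n\lesssim\|x\|\lesssim\sum_k|x|_k
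\end{equation}
for all $n$ and all finitely supported $x$.

Let $X$ be the closed linear span of the vectors $z_v$ in $Z$. We check the conditions of Proposition \ref{propcrit} for the systems $(z_v,z_v^*)_{v\in\Omega_n}$. Condition (a) follows from Lemma \ref{lemmatrace} and \eqref{eqFDD}, and (c) holds on the linear span of the $z_v$.

For (b), the vector $\sum_{v\in\Omega_n}g_vz_v$ has the coordinate $ag_v$ at $va$, the coordinate $g_v$ at $vab$, and no other nonzero coordinates. The functional $\sum_{v\in\Omega_n}g_vz_v^*$ has the coordinate $ag_v/2$ at $va$. Words in one cell have the same last two letters, so distinct words of a cell come from distinct $v$. Hence Lemma \ref{lemmagauss} applies, and the product in (b) is
$$\lesssim(\kappa_{n+1}+\kappa_{n+2})\,2^{n+1}/\kappa_{n+1}\lesssim2^n.$$
So $X$ is not Lipschitz approximable, and by Lemma \ref{lemmaapprox} it has no GCCR.
\end{proof}

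The exponent $p=2$ has to be excluded, since every closed convex subset of a Hilbert space is a $1$-Lipschitz retract. By the Maurey--Pisier theorem \cite{MP76}, an infinite dimensional space contains the $\ell_p^N$ uniformly when $p$ is the supremum of its types or the infimum of its cotypes. We therefore have the following.

\begin{corollary}
The spaces $c_0$ and $\ell_p$, $1\le p<\infty$, $p\ne2$, have subspaces which are not Lipschitz approximable. If every separable subspace of a Banach space $Y$ has a GCCR, then $Y$ has type $2-\ep$ and cotype $2+\ep$ for every $\ep\in(0,1)$.
\end{corollary}

\section{Compact retracts in subspaces of $\ell_p$}\label{secsub}

We return to the construction of retractions, this time without any projections on $X$. In this section $1<p<\infty$, and $X$ is a subspace of the $\ell_p$-sum of a sequence of finite dimensional spaces. We denote by $Q_m$ the projection of this sum onto its first $m$ summands, with $Q_0=0$. Our assumption on $X$ is the following.
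\begin{itemize}
\item[$(*)$] For some $L\ge1$ there is a sequence of $L$-Lipschitz, weak-to-norm continuous maps $B_X\to X$ converging pointwise to the identity.
\end{itemize}
Since $B_X$ is weakly compact, such maps have compact ranges. Condition $(*)$ holds if some sequence of compact operators converges pointwise to the identity, but we will need it for nonlinear maps. We first show that the maps can be chosen to act almost like the projections $Q_m$.

\begin{lemma}\label{lemmalocal}
Assume $(*)$ and put $C=2L+1$. For every $m\ge0$ and $\eta>0$ there is an $L$-Lipschitz map $f:B_X\to X$ with compact range such that, for all sufficiently large $m'$ and all $x\in B_X$,
$$\|Q_m(f(x)-x)\|\le\eta,\qquad\|(Id-Q_m)f(x)\|\le C\|(Q_{m'}-Q_m)x\|+\eta.$$
\end{lemma}
\begin{proof}
Let $\eta'=\eta/(2L+3)$. The pairs $(Q_mx,\|(Id-Q_m)x\|)$, $x\in B_X$, form a totally bounded set. So there is a finite set $A\subset B_X$ such that for each $x\in B_X$ some $a\in A$ satisfies
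$$\|Q_m(x-a)\|\le\eta',\qquad\|(Id-Q_m)a\|\le\|(Id-Q_m)x\|+\eta'.$$

Let $(\phi_n)$ be the maps in $(*)$. The functions $x\mapsto Q_m(\phi_n(x)-x)$ are continuous on the compact space $(B_X,w)$, take values in a fixed finite dimensional space, are uniformly bounded, and tend to $0$ pointwise. Hence they tend to $0$ weakly in the space of continuous functions. By Mazur's theorem there is a convex combination $f$ of maps $\phi_n$ with large indices which satisfies the first inequality, and for which $\|f(a)-a\|\le\eta'$ on $A$.

For $x$ and $a$ as above, $\|x-a\|\le2\|(Id-Q_m)x\|+2\eta'$. Therefore
$$\|(Id-Q_m)f(x)\|\le L\|x-a\|+\eta'+\|(Id-Q_m)a\|<C\|(Id-Q_m)x\|+\eta.$$
It follows that the sets
$$\{x\in B_X:\|(Id-Q_m)f(x)\|<C\|(Q_{m'}-Q_m)x\|+\eta\},\qquad m'>m,$$
cover $B_X$. They are relatively weakly open and increase with $m'$, so they equal $B_X$ for large $m'$.
\end{proof}

\begin{theorem}\label{theosub}
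If $X$ satisfies $(*)$, then $X$ has a GCCR.
\end{theorem}
\begin{proof}
Choose $q\in(0,1)$ with $C(q^{-2}-1)\le1/4$, and put $\ep_j=(1-q)q^j$ and $\eta_j=4^{-j-1}\ep_j$ for $j\ge1$. Let $(x_l)$ be dense in $B_X$, and let $m_0=0$ and $f_0=0$. Given $m_{l-1}$, we apply Lemma \ref{lemmalocal} with $m=m_{l-1}$ and $\eta=\eta_l$ to get a map $f_l$. We then take $m_l>m_{l-1}$ so large that the lemma holds with $m'=m_l$, and that $\|(Id-Q_{m_l})y\|\le\eta_{l+1}$ for $y=x_1,\dots,x_l$ and for all $y$ in the ranges of $f_1,\dots,f_l$. Writing $\Delta_l=Q_{m_l}-Q_{m_{l-1}}$, we have for $x\in B_X$
\begin{align}
\|Q_{m_{l-1}}(f_l(x)-x)\|&\le\eta_l,\label{eqhead}\\
\|(Id-Q_{m_{l-1}})f_l(x)\|&\le C\|\Delta_lx\|+\eta_l,\label{eqmid}\\
\|(Id-Q_{m_{j-1}})f_l(x)\|&\le\eta_j\qquad(j>l).\label{eqtail}
\end{align}
In particular the maps $f_l$ are uniformly bounded and $f_l(x)\to x$. Let
$$K=\{x\in X\;:\;\|\Delta_jx\|\le\ep_j\ \text{ for all }j\ge1\}.$$
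This is a convex compact subset of $B_X$. It contains a nonzero multiple of each nonzero $x_l$, so it is generating. As $B_X$ is a Lipschitz retract of $X$, it suffices to retract $B_X$ onto $K$.

For $x\in B_X$ and $j\ge1$ define
$$u_j(x)=2\sum_{l\ge1}q^{|j-l|}\big(\|\Delta_lx\|-\ep_l\big)^+,\qquad\rho_j=\frac{u_j}{\ep_j},\qquad s_j=\frac{\rho_j}{1+\rho_j},$$
and put $s_0=0$. By Young's inequality, $u=(u_j)$ is a Lipschitz map from $B_X$ into $\ell_p$. We have $\|\Delta_jx\|\le\ep_j(1+\rho_j/2)$. Also $qu_j\le u_{j+1}\le q^{-1}u_j$, that is, $\rho_j\le\rho_{j+1}\le q^{-2}\rho_j$. Hence
\begin{equation}\label{eqs}
0\le s_{j+1}-s_j\le(q^{-2}-1)\frac{s_j}{1+\rho_j}\le s_j\qquad(j\ge1).
\end{equation}
With $s_j=s_j(x)$ and $s_\infty=\lim_js_j$, we define the convex combination
$$R(x)=(1-s_\infty)x+\sum_{l\ge0}(s_{l+1}-s_l)f_l(x).$$
If $x\in K$ then all $s_j$ vanish, so $R(x)=x$.

Let us check that $R(x)\in K$. To estimate $\Delta_jf_l(x)$ we use \eqref{eqtail} for $l<j$, \eqref{eqmid} for $l=j$ and \eqref{eqhead} for $l>j$. This gives
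$$\|\Delta_jR(x)\|\le(1-s_j)\|\Delta_jx\|+C(s_{j+1}-s_j)\|\Delta_jx\|+\Big(s_j\eta_j+\sum_{l\ge j}(s_{l+1}-s_l)\eta_l\Big).$$
The first term is at most $\ep_j\frac{1+\rho_j/2}{1+\rho_j}=\ep_j-s_j\ep_j/2$. The second is at most $s_j\ep_j/4$, by \eqref{eqs} and the choice of $q$. In the third, \eqref{eqs} gives $s_{l+1}-s_l\le2^{l-j}s_j$, so it is at most $3s_j\eta_j\le s_j\ep_j/4$. Thus $\|\Delta_jR(x)\|\le\ep_j$.

It remains to show that $R$ is Lipschitz. Fix $x,y\in B_X$, and put $t_j=s_j(x)-s_j(y)$ and $v_j=f_j(x)-f_{j-1}(x)$. With its weights kept fixed, the formula for $R$ defines an $L$-Lipschitz map. Summation by parts shows that this map takes the value $x-\sum_{j\ge1}s_jv_j$ at $x$. Therefore
$$\|R(x)-R(y)\|\le L\|x-y\|+\Big\|\sum_{j\ge1}t_jv_j\Big\|.$$
Since $s_j=u_j/(\ep_j+u_j)$,
$$|t_j|\,(\ep_j+u_j(x))\le|u_j(x)-u_j(y)|.$$
Write $v_j=v_j'+v_j''$, where $v_j'=(\Delta_{j-1}+\Delta_j)v_j$ and $\Delta_0=0$. By \eqref{eqhead}--\eqref{eqtail},
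$$\|v_j'\|\lesssim\|\Delta_{j-1}x\|+\|\Delta_jx\|+\eta_j\lesssim\ep_j+u_j(x),\qquad\|v_j''\|\lesssim\eta_j\le4^{-j}\ep_j.$$
The vectors $v_j'$ with $j$ even are disjointly supported, and so are those with $j$ odd. Consequently
$$\Big\|\sum_jt_jv_j\Big\|\le2\Big(\sum_j|t_j|^p\|v_j'\|^p\Big)^{1/p}+\sum_j|t_j|\,\|v_j''\|\lesssim\|u(x)-u(y)\|_{\ell_p}\lesssim\|x-y\|.\qedhere$$
\end{proof}

\section{A compact retract without the compact approximation property}\label{secnocap}

Our last goal is a space which satisfies $(*)$ and fails the CAP. The nonlinear maps will be truncations of coefficients. They make the inclusions in a certain increasing scale of spaces $(Y_s)$ approximable in the sense of $(*)$, while the traces of Section \ref{secno} prevent the approximation of $Y_1\to Y_2$ by compact operators. Following the idea of Willis \cite{Wil92}, we then assemble the whole scale into a single space.

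Fix $2<p<\infty$ and keep the notation of Section \ref{secno}. For each of the $2^n$ characters $\chi$ of the group $\Omega_n$, $n\ge1$, put
$$u_\chi=\kappa_n^{-1}\sum_{v\in\Omega_n}\chi(v)z_v,\qquad u_\chi^*=\kappa_n2^{-n}\sum_{v\in\Omega_n}\chi(v)z_v^*.$$
These form a biorthogonal system, and $\beta_n=2^{-n}\sum_\chi u_\chi^*\otimes u_\chi$. For $x\in V$ let $c_n(x)=(u_\chi^*(x))_\chi\in\R^{2^n}$. The vector $u_\chi$ is supported on $\Omega_{n+1}\cup\Omega_{n+2}$, where its coordinates have modulus $1/\kappa_n$. So
\begin{equation}\label{equ}
|u_\chi|_{n+1}+|u_\chi|_{n+2}\lesssim1.
\end{equation}
By Parseval's identity, and H\"older's inequality over the cells,
\begin{equation}\label{eqc}
\|c_n(x)\|_{\ell_p}\le\|c_n(x)\|_{\ell_2}\le\kappa_n2^{-n/2}\big\|x|_{\Omega_{n+1}}\big\|_{\ell_2}\lesssim|x|_{n+1}.
\end{equation}

Put $a=\alpha/4$ and $\vartheta=a/4$, and choose $\gamma>0$ with $6\gamma<\min\{a/2,\vartheta(p-2)\}$. Then $\nu:=a-6\gamma-2\vartheta>0$. For $1\le s\le3$, let $Y_s$ be the space of those $x\in V$ for which
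\begin{equation}\label{eqYs}
\|x\|_{Y_s}^p=\sum_{n\ge1}\Big[\big(2^{-asn}|x|_{n+1}\big)^p+\big(2^{-\gamma sn}\|c_n(x)\|_{\ell_2}\big)^p+\|c_n(x)\|_{\ell_p}^p\Big]
\end{equation}
is finite. Each $Y_s$ is isometric to a subspace of an $\ell_p$-sum of finite dimensional Euclidean spaces, and $\|x\|_{Y_t}\le\|x\|_{Y_s}$ for $s\le t$.

\begin{lemma}\label{lemmaclip}
There are maps $G_N:V\to V$, $N\in\N$, with $G_N(0)=0$, and a constant $L_0$, with the following property. Whenever $1\le s<t\le3$, each $G_N$ is an $L_0$-Lipschitz and weak-to-norm continuous map from $B_{Y_s}$ into $Y_t$, and $G_N(x)\to x$ in $Y_t$ for every $x\in B_{Y_s}$.
\end{lemma}
\begin{proof}
Let $\phi_n(r)=\sign(r)(|r|-2^{-\vartheta n})^+$, and define
$$H_n(x)=\sum_{\chi}\phi_n(u_\chi^*(x))\,u_\chi,\qquad D_N(x)=\sum_{n\ge N}H_n(x),\qquad G_N(x)=x-D_N(x),$$
where $\chi$ runs over the characters of $\Omega_n$ and the series is taken coordinatewise. For $n<N$ we have $c_n(G_N(x))=c_n(x)$. For $n\ge N$, the vector $c_n(G_N(x))$ is obtained by truncating the entries of $c_n(x)$ to the interval $[-2^{-\vartheta n},2^{-\vartheta n}]$.

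Let $x,y\in B_{Y_s}$. Since $\|c_n(x)\|_{\ell_2}\le2^{3\gamma n}$, at most $2^{(6\gamma+2\vartheta)n}$ coefficients of $H_n(x)$ are nonzero, and the same holds for $y$. Each coefficient of $H_n(x)-H_n(y)$ has modulus at most $\|x-y\|_{Y_s}$. Only $H_{n-1}$ and $H_n$ contribute to the coordinates in $\Omega_{n+1}$, so \eqref{equ} gives
\begin{equation}\label{eqsparse}
2^{-an}|D_N(x)-D_N(y)|_{n+1}\lesssim2^{-\nu n}\|x-y\|_{Y_s},
\end{equation}
and the left hand side vanishes for $n<N$. This controls the first term in \eqref{eqYs}. Truncation does not increase distances in the other two terms. Hence $G_N:B_{Y_s}\to Y_t$ is Lipschitz, with a constant independent of $N$, $s$ and $t$. The convergence $D_N(x)\to0$ in $Y_t$ follows from \eqref{eqsparse} with $y=0$, together with $|\phi_n(r)|\le|r|$.

For $x\in B_{Y_s}$ and $n\ge N$ we have
\begin{align*}
2^{-atn}|G_N(x)|_{n+1}&\lesssim2^{-a(t-s)n}+2^{-\nu n},\\
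2^{-\gamma tn}\|c_n(G_N(x))\|_{\ell_2}&\le2^{-\gamma(t-s)n},\\
\|c_n(G_N(x))\|_{\ell_p}^p&\le2^{-\vartheta(p-2)n}\|c_n(x)\|_{\ell_2}^2\le2^{(6\gamma-\vartheta(p-2))n}.
\end{align*}
So the series defining $\|G_N(x)\|_{Y_t}^p$ converges uniformly on $B_{Y_s}$. Each coordinate of $G_N(x)$ is a continuous function of finitely many coordinates of $x$, and the weak-to-norm continuity follows.
\end{proof}

Let $\D_n$, $n\ge0$, be the partition of $[1,2)$ into half-open dyadic intervals of length $2^{-n}$, and let $\D=\bigcup_n\D_n$. We write $|I|$ for the length of $I$ and $r(I)$ for its right endpoint. Our space $X$ consists of the families $\mu=(\mu(I))_{I\in\D}$ such that $\mu(I)\in Y_{r(I)}$, $\mu(I)=\mu(I')+\mu(I'')$ whenever $I'$ and $I''$ are the two halves of $I$, and
$$\|\mu\|^p=\sum_{I\in\D}|I|^{-p/2}\|\mu(I)\|_{Y_{r(I)}}^p<\infty.$$
It is isometric to a subspace of an $\ell_p$-sum of finite dimensional Euclidean spaces. By Dvoretzky's theorem it is isomorphic to a subspace of $\ell_p$.

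\begin{prop}\label{propnocap}
The space $X$ fails the CAP.
\end{prop}
\begin{proof}
Define $U:Y_1\to X$ and $W:X\to Y_2$ by $(Uy)(I)=|I|y$ and $W\mu=\mu([1,2))$. Both operators are bounded, the first one because $\sum_n2^{n}2^{-np/2}<\infty$. Their composition $WU$ is the inclusion of $Y_1$ into $Y_2$.

For the vectors and functionals of Lemma \ref{lemmatrace}, \eqref{eqc} and \eqref{eqYs} give
$$\|y_j\|_{Y_1}\lesssim|y_j|_{n+1}+|y_j|_{n+2}+|y_j|_{n+3},\qquad\|\varphi_j\|_{Y_2^*}\le2^{2a(n+1)}|\varphi_j|_{n+2}^*.$$
So $\sum_j\|\varphi_j\|_{Y_2^*}\|y_j\|_{Y_1}\lesssim2^{-\alpha n/2}$. Therefore $\Lambda(T)=\lim_n\beta_n(WTU)$ exists for every bounded operator $T$ on $X$, and has the form
$$\Lambda(T)=\sum_ix_i^*(Tx_i)\quad\text{with}\quad\sum_i\|x_i^*\|\,\|x_i\|<\infty.$$
Such a functional is continuous for the topology of uniform convergence on compact sets. Clearly $\Lambda(Id)=1$.

Now let $T$ be compact. The vectors $u_\chi$ are bounded in $Y_1$ by \eqref{equ} and \eqref{eqc}, so all the vectors $WTUu_\chi$ lie in one compact set $A\subset Y_2$. By the last term in \eqref{eqYs},
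$$|\beta_n(WTU)|\le\sup_{y\in A}\|c_n(y)\|_{\ell_p}\longrightarrow0.$$
Thus $\Lambda$ vanishes on the compact operators, and the identity is not in their closure.
\end{proof}

To use Lemma \ref{lemmaclip}, we have to recover $\mu$ from its values $\mu(I)$ after passing from each $Y_{r(I)}$ to a later space of the scale. Let $X^+$ be the space of all families $y=(y_I)$, indexed by $\bigcup_{n\ge1}\D_n$, with $y_I\in Y_{r(I)+|I|}$ and
$$\|y\|^p=\sum_I|I|^{-p/2}\|y_I\|_{Y_{r(I)+|I|}}^p<\infty.$$

\begin{lemma}\label{lemmashift}
There is a bounded operator $S:X^+\to X$ such that $S\big((\mu(I))_I\big)=\mu$ for every $\mu\in X$.
\end{lemma}
\begin{proof}
Let $\omega_I$ be the uniform probability measure on the translated interval $I+2|I|\subset\R$. For $I\in\D_n$, $n\ge1$, put $\psi_I=\omega_I-\omega_{\hat I}$, where $\hat I\in\D_{n-1}$ contains $I$. With $h=|I|$, the measure $\psi_I$ has total mass $0$, its density has modulus at most $1/h$, and it is concentrated on $[r(I)+h,r(I)+5h]$. For finitely supported $y$ we define
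$$(Sy)(J)=\sum_I\psi_I(J)\,y_I,\qquad J\in\D.$$
This family is additive in $J$. If $\psi_I(J)\ne0$ then $r(J)>r(I)+|I|$, so $\|y_I\|_{Y_{r(J)}}\le\|y_I\|_{Y_{r(I)+|I|}}$. It is therefore enough to show that the matrix
$$\big(|J|^{-1/2}\,|\psi_I(J)|\,|I|^{1/2}\big)_{J,I}$$
is bounded on $\ell_p$.

Fix $k\ge0$ and $n\ge1$. For $J\in\D_k$, the number $\psi_I(J)$ can be nonzero only if an endpoint of $J$ lies in $[r(I)+h,r(I)+5h]$. This happens for at most ten $I\in\D_n$. Thus
$$\sum_{I\in\D_n}|\psi_I(J)|\le10\min\{1,2^{n-k}\},\qquad\sum_{J\in\D_k}|\psi_I(J)|\le2.$$
By Schur's test, the block of the matrix indexed by $\D_k\times\D_n$ has norm
$$\lesssim2^{(k-n)/2}\min\{1,2^{(n-k)/p'}\}\le2^{-(1/2-1/p)|k-n|}.$$
This is summable in $k-n$, so $S$ extends to a bounded operator on $X^+$.

Let $\mu\in X$ and $J=[c,d)\in\D_k$, and take $n>k$ and $h=2^{-n}$. By the additivity of $\mu$, and since $\omega_{[1,2)}(J)=0$,
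$$\sum_{m=1}^n\sum_{I\in\D_m}\psi_I(J)\mu(I)=\sum_{I\in\D_n}\omega_I(J)\mu(I)=\sum_{\substack{I\in\D_n\\I\subset[c-2h,d-2h)}}\mu(I).$$
The last sum differs from $\mu(J)$ by at most four terms $\pm\mu(I)$ with $I\in\D_n$ and $r(I)\le d$. Each of them has norm at most $2^{-n/2}\|\mu\|$ in $Y_d$. Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{theorem}\label{theonocap}
For every $2<p<\infty$ there is a subspace of $\ell_p$ which has a generating convex compact Lipschitz retract and fails the compact approximation property.
\end{theorem}
\begin{proof}
By Proposition \ref{propnocap} and Theorem \ref{theosub}, it suffices to show that $X$ satisfies $(*)$. If $\mu\in B_X$, then $\mu(I)\in B_{Y_{r(I)}}$ for every $I$. Define $\Phi_N:B_X\to X^+$ by
$$\Phi_N(\mu)_I=\begin{cases}G_N(\mu(I))&\text{if }|I|\ge2^{-N},\\0&\text{otherwise.}\end{cases}$$
We apply Lemma \ref{lemmaclip} with $s=r(I)$ and $t=r(I)+|I|$. It shows that $\Phi_N$ is $L_0$-Lipschitz. Since only finitely many components are nonzero, $\Phi_N$ is also weak-to-norm continuous. By dominated convergence, $\Phi_N(\mu)\to(\mu(I))_I$ in $X^+$. Hence, by Lemma \ref{lemmashift}, the maps $S\circ\Phi_N$ are as required in $(*)$.
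\end{proof}

\end{document}
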